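\documentclass[a4paper]{article}
\usepackage[a4paper,width=150mm,top=25mm,bottom=35mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\covol}{covol}

\title{A Lindel\"of-on-average bound for $GL(n)$ Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the suitably normalized unitary Eisenstein series for $GL_n(\Z)$ induced from $GL_{n-1}\times GL_1$ satisfy the Lindel\"of hypothesis in mean square at every point of the symmetric space. This was known for $n=2$ by work of Kelmer, Kontorovich and Lutsko. We also prove a sup-norm bound for minimal parabolic Eisenstein series whose saving in the exponent grows linearly with $n$. Both results rest on a sharp count of pairs of almost isometric sublattices of an arbitrary Euclidean lattice.
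\end{abstract}

\tableofcontents

\section{Introduction}

The value of a unitary Eisenstein series at a fixed point behaves in many ways like an $L$-function on the critical line. For the modular surface one expects $E(z,\frac12+it)\ll_z \abs{t}^{\epsilon}$, and at $z=i$ this contains the Lindel\"of hypothesis. The trivial exponent $\frac12$ was lowered to $\frac38$ by Young \cite{Yo18}, with extensions in \cite{HX17} and \cite{As19}, and to $\frac13$ by Blomer \cite{Bl20}. In mean square the conjecture is a theorem. Kelmer, Kontorovich and Lutsko \cite{KKL} showed that
\begin{equation}\label{eq:KKL}
	\int_{-T}^T \abs{E(z,\tfrac12+it)}^2dt\ll T(\log T)^{O(1)}
\end{equation}
for every $z$, and Bajpai and Holm \cite{BH26} have since refined the power of the logarithm for almost all $z$.

Much less is known for $GL_n$. Strong bounds are available if one also integrates over the point, see Jana and Kamber \cite{JK}. At a fixed point, and outside degenerate cases such as the Epstein zeta function, the only mean square bound we know of comes from the local Weyl law. It treats Eisenstein series as if they filled the whole spectrum and gives $T^{n(n+1)/2-1}$, whereas the largest family of Eisenstein series has size $T^{n(n-1)/2}$. In this paper we remove the whole excess factor $T^{n-1}$ for that family. This establishes the analogue of \eqref{eq:KKL} for every $n$, up to $T^{\epsilon}$ and without any Diophantine condition on the point.

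What separates these series from cusp forms is the $GL_1$ factor of the Levi subgroup. It allows us to write them as sums over sublattices of corank one, and Bessel's inequality then turns the mean square into a counting problem. The same factor makes the Hecke eigenvalues correlate with a character, which gives an efficient amplifier. Combining the latter with our count we also obtain a bound for individual values. For cusp forms on $GL_n$ a power saving is due to Blomer and Maga \cite{BM16}, and its explicit form in \cite{Gi} tends to zero as $n$ grows. For Eisenstein series we save about $n/8$.

\subsection{Set-up and notation}

Let $\Pc_k$ be the space of positive definite $k\times k$ matrices. We write $Y[X]=X^tYX$ and $\Gamma_k=GL_k(\Z)$, and we fix a $GL_k(\R)$-invariant measure $dY$. Put $\Vert Y\Vert=\tr Y+\tr Y^{-1}$. A function has moderate growth if it is $\ll\Vert Y\Vert^{O(1)}$. If $e^{h_1},\dots,e^{h_k}$ are the eigenvalues of $Y^{-1}Y'$, we set $d(Y,Y')=\max_j\abs{h_j}$. This is an invariant metric, and a ball of radius $\delta\leq1$ has volume $\asymp\delta^{k(k+1)/2}$.

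Define $y_1,\dots,y_k>0$ by requiring that $(y_1\cdots y_j)^2$ is the $j$-th leading principal minor of $Y$. For $\nu\in\C^k$ put
\begin{equation*}
	p_{\nu}(Y)=\prod_{j=1}^k y_j^{-\nu_j-\rho_j},\qquad \rho_j=\frac{k+1}{2}-j.
\end{equation*}
A function $u$ on $\Pc_k$ has \emph{type} $\nu$ if it is an eigenfunction of all invariant differential operators with the same eigenvalues as $p_\nu$. Then $u\det^{-s/2}$ has type $(\nu_j+s)_j$, and $u^{\vee}(Y)=u(Y^{-1})$ has type $-\nu$. For a point-pair invariant $\Phi$, Selberg's principle states that
\begin{equation}\label{eq:selberg}
	\int_{\Pc_k}\Phi(S,Y)u(Y)dY=\hat{\Phi}(\nu)u(S),\qquad \hat\Phi(\nu)=\int_{\Pc_k}\Phi(1,Y)p_\nu(Y)dY,
\end{equation}
whenever the integrals converge absolutely.

Fix $n\geq2$ and a compact set $\Omega\subset\{Q\in\Pc_n\colon\det Q=1\}$, which we may take to be stable under inversion. Let $\mathcal{M}_k$ be the set of integral $n\times k$ matrices of rank $k$, so that $\mathcal{M}_k/\Gamma_k$ is the set of sublattices of $\Z^n$ of rank $k$. For $k<n$ and a $\Gamma_k$-invariant function $u$ of moderate growth and type $\nu$ we define
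\begin{equation*}
	Z(u,s;Q)=\sum_{X\in\mathcal{M}_k/\Gamma_k}u(Q[X])\det(Q[X])^{-\frac n4-\frac s2},\qquad \kappa=\frac{n-k+1}{2}.
\end{equation*}
This is Maa\ss' zeta function with Gr\"o\ss encharakter \cite{Ma71}. It converges for large $\Re(s)$ and continues meromorphically to $\C$, with unitary axis $\Re(s)=0$. The subsum over primitive sublattices is the Eisenstein series $E(u,s;Q)$ induced from $u\otimes1$ on $GL_k\times GL_{n-k}$. If $u$ is a Hecke eigenform, then
\begin{equation*}
	Z(u,s;Q)=L(\kappa+s,u)E(u,s;Q).
\end{equation*}
For $k=n-1$ this is the usual normalization by $L(1+s,u)$.

The minimal parabolic Eisenstein series is $E_k(Y,\nu)=\sum_{\gamma\in\Gamma_k/B_k}p_\nu(Y[\gamma])$, where $B_k$ is the upper triangular subgroup. It converges absolutely when $\Re(\nu_j-\nu_{j+1})>1$ for all $j$, and it satisfies the Hecke relation
\begin{equation}\label{eq:hecke}
	\sum_{\substack{X\in\Z^{k\times k}/\Gamma_k\\ \det X\neq0}}\frac{E_k(Y[X],\nu)}{\abs{\det X}^{w}}=E_k(Y,\nu)\prod_{j=1}^k\zeta\Big(w+\nu_j-\frac{k-1}{2}\Big).
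\end{equation}
Summing in stages we obtain
\begin{equation}\label{eq:stages}
	Z(E_{n-1}(\cdot,\nu),0;Q)=E_n(Q,\lambda)\prod_{j<n}\zeta(1+\nu_j)\quad\text{for }\nu_j=\lambda_j-\lambda_n.
\end{equation}
We put $\mathfrak{a}=\{t\in\R^n\colon\sum_j t_j=0\}$.

A \emph{spectral family of rank $k$} is a measure space $(\mathfrak{F},du)$ which measurably parametrizes $\Gamma_k$-invariant functions $u$ of moderate growth and of type $\nu=\nu(u)$, subject to two conditions.
\begin{itemize}
\item We have $\abs{\Re(\nu_j)}\leq\frac12$, and $-\nu$ is a permutation of $\overline{\nu}$.
\item Every bounded, compactly supported $F$ on $\Pc_k/\Gamma_k$ satisfies Bessel's inequality
\begin{equation}\label{eq:bessel}
	\int_{\mathfrak{F}}\Big\vert\int_{\Pc_k/\Gamma_k}F(Y)u(Y)dY\Big\vert^2du\ll\Vert F\Vert_2^2.
\end{equation}
\end{itemize}
Let $\mathcal{B}_k$ be an orthonormal basis of Hecke--Maa\ss\ cusp forms on $\R_+\backslash\Pc_k/\Gamma_k$, with $\mathcal{B}_1=\{1\}$. By the Jacquet--Shalika bound \cite{JS81}, the functions $\phi\det^{-it/2}$ with $\phi\in\mathcal{B}_k$ and $t\in\R$ form a spectral family. By Langlands' spectral decomposition \cite{La76}, so do the unitary Eisenstein series induced from cusp forms on a Levi subgroup of $GL_k$. This includes the functions $E_k(\cdot,it)$ with Lebesgue measure on $t\in\R^k$.

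Implied constants may depend on $n$, $\Omega$, $\epsilon$ and the constant in \eqref{eq:bessel}. We write $x_+=\max(x,0)$.

\subsection{Statement of results}

Our main theorem treats all ranks $k$ at once.

\begin{theorem}\label{th:mean}
Let $1\leq k\leq n-1$ and let $\mathfrak{F}$ be a spectral family of rank $k$. For $Q\in\Omega$ and $T\geq1$ we have
\begin{equation*}
	\int_{\abs{\nu(u)}\leq T}\abs{Z(u,0;Q)}^2du\ll T^{\frac{nk}{2}+\epsilon}.
\end{equation*}
\end{theorem}

The most important case is $k=n-1$.

\begin{cor}\label{cor:main}
For $Q\in\Omega$ and $T\geq1$ we have
\begin{align}
	\sum_{\substack{\phi\in\mathcal{B}_{n-1}\\ \abs{\nu(\phi)}\leq T}}\int_{-T}^T\abs{L(1+it,\phi)E(\phi,it;Q)}^2dt&\ll T^{\frac{n(n-1)}{2}+\epsilon},\label{eq:cusp}\\
	\int_{\substack{t\in\mathfrak{a}\\ \abs{t}\leq T}}\abs{E_n(Q,it)}^2dt&\ll T^{\frac{n(n-1)}{2}+\epsilon}.\label{eq:borel}
\end{align}
\end{cor}

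\begin{rem}
\begin{itemize}
\item By Weyl's law \cite{LV07} the pairs $(\phi,t)$ in \eqref{eq:cusp} have total measure $\asymp T^{n(n-1)/2}$. Thus \eqref{eq:cusp} is the Lindel\"of hypothesis on average.
\item For $k=1$ the theorem concerns the Epstein zeta function, studied in \cite{Bl20} and \cite{KKL}. We claim no novelty in this case.
\item For $n=3$ the continuous spectrum consists of the two families in the corollary and the Epstein zeta function. Here $L(1+it,\phi)\gg T^{-\epsilon}$ by \cite{HR95}. Hence the whole continuous spectrum contributes $O(T^{3+\epsilon})$ to the local Weyl law at any point, while the main term has size $T^5$.
\item For each $Q\in\Omega$, the bound \eqref{eq:borel} gives $E_n(Q,it)\ll\abs{t}^{\frac{n(n-1)}{4}-\frac{n-1}{2}+\epsilon}$ outside a set of $t$ of density zero. The exponent in Sarnak's local bound \cite{Sa04} is $\frac{n(n-1)}{4}$.
\item We do not treat series induced from cusp forms on a Levi subgroup all of whose blocks have size at least two.
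\end{itemize}
\end{rem}

Our second theorem has no exceptional set.

\begin{theorem}\label{th:sup}
Let $n\geq3$ and $\eta>0$. If $\tau\in\mathfrak{a}$ satisfies $T=\abs{\tau}\geq2$ and $\abs{\tau_i-\tau_j}\geq\eta T$ for $i\neq j$, then
\begin{equation*}
	\sup_{Q\in\Omega}\abs{E_n(Q,i\tau)}\ll_{\eta} T^{\frac{n(n-1)}{4}-\frac{n(n-2)}{8(n+2)}+\epsilon}.
\end{equation*}
\end{theorem}

Both theorems come from one counting result. Let $N_k(H,\delta)$ be the number of pairs $(X,X')\in\mathcal{M}_k^2$, modulo the diagonal action of $\Gamma_k$, such that
\begin{equation*}
	\det Q[X]\leq H^2,\qquad\det Q[X']\leq H^2\qquad\text{and}\qquad d(Q[X],Q[X'])\leq\delta.
\end{equation*}

\begin{prop}\label{pr:count}
There is $C=C(n)$ such that, for $1\leq k\leq n$, $Q\in\Omega$, $H\geq1$ and $0<\delta\leq1$,
\begin{equation*}
	N_k(H,\delta)\ll H^{\max(2n-k-1,\,n)+\epsilon}\big(1+\delta H^{2/k}\big)^C.
\end{equation*}
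\end{prop}

For $k\in\{n-1,n\}$ and $\delta\leq H^{-2/k}$ this is sharp, since there are $\gg H^n$ pairs with $X=X'$. For $k=1$ one is counting small values of a quadratic form of signature $(n,n)$, the problem treated by Eskin, Margulis and Mozes \cite{EMM98}. In general one has to count almost isotropic sublattices, including very unbalanced ones. To do this without loss we bound mixed moments of all successive minima along expanding translates in $SO(n,n)$, up to and including the critical exponents. The precise statement is Proposition~\ref{pr:moment}.

\section{The reduction to a counting problem}

In this section $k<n$. We first record the functional equation of $Z$. The argument is that of Selberg and Maa\ss\ \cite{Ma71}, and we include it because we need uniformity. Put $\Gamma_{\R}(s)=\pi^{-s/2}\Gamma(s/2)$ and
\begin{equation*}
	\gamma_\nu(s)=\prod_{j=1}^k\big(\kappa^2-(s+\nu_j)^2\big)\Gamma_{\R}(\kappa+s+\nu_j).
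\end{equation*}

\begin{lemma}\label{lm:theta}
For each $Q\in\Pc_n$ of determinant one there is a function $\vartheta_Q^*$ on $\Pc_k/\Gamma_k$ such that
\begin{equation}\label{eq:theta_int}
	\gamma_\nu(s)Z(u,s;Q)=\int_{\Pc_k/\Gamma_k}\vartheta^*_Q(Y)u(Y)\det(Y)^{-\frac s2}dY
\end{equation}
for all $\Gamma_k$-invariant $u$ of moderate growth and type $\nu$. For Minkowski reduced $Y$ it satisfies
\begin{equation}\label{eq:theta_decay}
	\vartheta_Q^*(Y)\ll_n\Vert Q\Vert^{\frac{nk}{2}}\exp\big(-c_n\Vert Y\Vert/\Vert Q\Vert\big)
\end{equation}
with $c_n>0$. The function \eqref{eq:theta_int} is entire, bounded in vertical strips, and equal to $\gamma_{-\nu}(-s)Z(u^\vee,-s;Q^{-1})$.
\end{lemma}

\begin{proof}
Let $f_S(Y)=\det(Y)^{-n/4}e^{-\pi\tr(SY^{-1})}$ and $\vartheta_Q=\sum_{X\in\Z^{n\times k}}f_{Q[X]}$. Poisson summation gives $\vartheta_Q(Y)=\vartheta_{Q^{-1}}(Y^{-1})$. In the variable $W=Y^{-1}$ consider the invariant operator
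\begin{equation*}
	D=\det(W)^{1+\frac n4}\det(\partial_W)\det(W)^{-\frac n4},\qquad \partial_W=\Big(\frac{1+\delta_{ij}}{2}\frac{\partial}{\partial W_{ij}}\Big)_{i,j}.
\end{equation*}
It satisfies $Df_S=(-\pi)^k\det(SY^{-1})f_S$. Let $D'$ be the conjugate of $D$ by $Y\mapsto Y^{-1}$. Invariant operators commute, so $DD'\vartheta_Q$ obeys the same transformation law as $\vartheta_Q$, and only $X\in\mathcal{M}_k$ contribute to it.

By invariance, $DD'f_S/f_S$ is a polynomial in the eigenvalues of $SY^{-1}$. Thus $DD'f_S\ll\det(Y)^{-n/4}e^{-\tr(SY^{-1})}$. If $Y$ is reduced, then $Y^{-1}\asymp\operatorname{diag}(w_1,\dots,w_k)$ as a quadratic form, for some $w_j>0$. Every column of $X\in\mathcal{M}_k$ is non-zero, so
\begin{equation*}
	DD'\vartheta_Q(Y)\ll\Vert Q\Vert^{\frac{nk}{2}}\prod_j w_j^{-\frac n4}e^{-cw_j/\Vert Q\Vert}.
\end{equation*}
The transformation law gives the same bound with $w_j^{-1}$ in place of $w_j$. The geometric mean of the two bounds is the right hand side of \eqref{eq:theta_decay}.

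The gamma integral for $\Pc_k$ says that the transform \eqref{eq:selberg} of $\det(SY^{-1})^{a/2}e^{-\pi\tr(SY^{-1})}$ is a constant multiple of $\prod_j\Gamma_{\R}(a+\nu_j-\frac{k-1}{2})$. Comparing $a=\frac n2$ with $a=\frac n2+2$ shows that the formal adjoint of $D$ acts on $p_\nu$ by a non-zero constant times $\prod_j(\kappa+\nu_j)$. For $D'$ we get $\prod_j(\kappa-\nu_j)$. Unfolding for large $\Re(s)$ now gives \eqref{eq:theta_int}, with $\vartheta_Q^*$ a constant multiple of $DD'\vartheta_Q$. The last assertions follow from \eqref{eq:theta_decay} and the transformation law.
\end{proof}

Next we need a large sieve inequality.

\begin{lemma}\label{lm:sieve}
Let $\mathfrak{F}$ be a spectral family of rank $k$ and let $T\geq 1$. Suppose that $\alpha\colon\mathcal{M}_k/\Gamma_k\to\C$ is bounded by $1$ and supported on $\det Q[X]\leq H^2$. Then
\begin{equation*}
	\int_{\abs{\nu(u)}\leq T}\Big\vert\sum_{X\in\mathcal{M}_k/\Gamma_k}\alpha(X)u(Q[X])\Big\vert^2du\ll T^{\frac{k(k+1)}{2}}N_k(H,T^{-1}).
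\end{equation*}
\end{lemma}

\begin{proof}
Let $\Phi_\delta$ be the indicator function of $d(S,Y)\leq\delta$ and put $F(Y)=\sum_{X\in\mathcal{M}_k}\alpha(X)\Phi_\delta(Q[X],Y)$. Opening the square and unfolding gives
\begin{equation}\label{eq:L2}
	\Vert F\Vert_2^2\ll\delta^{\frac{k(k+1)}{2}}N_k(H,2\delta).
\end{equation}
This also holds for $k=n$. Take $\delta=c/T$ with $c\leq\frac12$ small. If $\abs{\nu}\leq T$, then $\Re(p_\nu(Y))\geq\frac12$ for $d(1,Y)\leq\delta$, so that $\vert\hat\Phi_\delta(\nu)\vert\gg\delta^{k(k+1)/2}$. By \eqref{eq:selberg}, the integral of $Fu$ over $\Pc_k/\Gamma_k$ is $2\hat\Phi_\delta(\nu)$ times the sum in the statement. The claim follows from \eqref{eq:bessel} and \eqref{eq:L2}.
\end{proof}

\section{On averages of successive minima}

Let $\B$ be the set of real antisymmetric $n\times n$ matrices of operator norm at most $1$. We normalize Lebesgue measure $dA$ so that $\B$ has volume $1$. For $R\geq1$ and antisymmetric $A$ define a map on $\R^{2n}=\R^n\oplus\R^n$ by
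\begin{equation*}
	g_{R,A}(x,y)=\big(R(x+Ay),R^{-1}y\big).
\end{equation*}
It has determinant one and preserves the quadratic form $x\cdot y$. Moreover,
\begin{equation}\label{eq:compose}
	g_{R',A'}\,g_{R,A}=g_{RR',\,A+R^{-2}A'}.
\end{equation}

We call $c\in\R^{2n}$ \emph{admissible} if
\begin{equation*}
	c_1\geq\dots\geq c_{2n}\geq0\qquad\text{and}\qquad c_1+\dots+c_d\leq d(2n-1-d)\ \text{ for }1\leq d\leq n.
\end{equation*}
Let $J(g,V)$ be the factor by which a linear map $g$ multiplies volume on a subspace $V$. For a complete flag $0=V_0\subset\dots\subset V_{2n}=\R^{2n}$ put $r_j(g)=J(g,V_j)/J(g,V_{j-1})$. The following estimate is proved in Appendix~\ref{app}.

\begin{lemma}\label{lm:flag}
There is $C_0=C_0(n)$ such that, for all complete flags, all admissible $c$ and all $R\geq1$,
\begin{equation*}
	\int_{\B}\prod_{j=1}^{2n}r_j(g_{R,A})^{-c_j}dA\leq C_0.
\end{equation*}
\end{lemma}

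Write $\mu_1(\Lambda)\leq\dots\leq\mu_{2n}(\Lambda)$ for the successive minima of a lattice $\Lambda\subset\R^{2n}$.

\begin{prop}\label{pr:moment}
Let $c$ be admissible. For $R\geq1$, and uniformly for $\Lambda$ in a compact set of lattices of covolume one, we have
\begin{equation*}
	\int_{\B}\prod_{j=1}^{2n}\mu_j(g_{R,A}\Lambda)^{-c_j}dA\ll R^{\epsilon}.
\end{equation*}
\end{prop}

The scheme of the proof, including the weights $d(2n-d)$, is taken from \cite{EMM98}. We replace the height function used there by one built from a concave polygon, in the manner of Grayson \cite{Gr84}.

\begin{proof}
Fix $R_0\geq2$ and let $K$ be large in terms of $R_0$. For a lattice $\Lambda$ of covolume one, let $e^{-h_d(\Lambda)}$ be the least covolume of a sublattice of rank $d$. Minkowski's second theorem gives
\begin{equation}\label{eq:mink}
	h_d(\Lambda)=-\sum_{j\leq d}\log\mu_j(\Lambda)+O_n(1).
\end{equation}
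Let $P_\Lambda$ be the least concave majorant of $d\mapsto h_d(\Lambda)-Kd(2n-d)$ on $\{0,\dots,2n\}$. For a function $P$ vanishing at $0$ and $2n$ put
\begin{equation*}
	m(P)=\exp\sum_{j=1}^{2n}c_j\big(P(j)-P(j-1)\big)=\exp\sum_{d=1}^{2n-1}(c_d-c_{d+1})P(d).
\end{equation*}
This is non-decreasing in $P$. Define $f(\Lambda)=m(P_\Lambda)$. The main term of \eqref{eq:mink} is concave in $d$, so $f(\Lambda)\asymp_K\prod_j\mu_j(\Lambda)^{-c_j}$.

Let $\mathcal{F}$ be a chain $0=M_0\subset\dots\subset M_r=\Lambda$ of primitive sublattices of ranks $d_0<\dots<d_r$. Let $P_{\mathcal{F}}$ be the piecewise linear function with values $-\log\covol(M_i)-Kd_i(2n-d_i)$ at the $d_i$. By concavity $P_{\mathcal{F}}\leq P_\Lambda$. For $g=g_{R_0,A}$ and any complete real flag refining $\mathcal{F}$ we have
\begin{equation*}
	m(P_{g\mathcal{F}})=m(P_{\mathcal{F}})\prod_jr_j(g)^{-c_j'},
\end{equation*}
where $c'$ is obtained by averaging $c$ over each block $(d_{i-1},d_i]$. Averaging does not increase partial sums, so $c'$ is admissible. Lemma~\ref{lm:flag} yields
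\begin{equation}\label{eq:chain}
	\int_{\B}m(P_{g_{R_0,A}\mathcal{F}})dA\leq C_0f(\Lambda).
\end{equation}

Choose independent vectors realizing the successive minima of $\Lambda$, and let $\Lambda_d$ be the intersection of $\Lambda$ with the span of the first $d$ of them. Let $g=g_{R_0,A}$ with $A\in\B$. Suppose that $0<d<2n$ and $P_{g\Lambda}(d)=h_d(g\Lambda)-Kd(2n-d)$. Concavity gives $(2h_d-h_{d-1}-h_{d+1})(g\Lambda)\geq2K$. By \eqref{eq:mink} we get $\mu_{d+1}(g\Lambda)\gg e^{2K}\mu_d(g\Lambda)$, and therefore $\mu_{d+1}(\Lambda)\gg e^{2K}R_0^{-2}\mu_d(\Lambda)$. A sublattice of $\Lambda$ of rank $d$ which is not contained in $\Lambda_d$ then has covolume
\begin{equation*}
	\gg\mu_1(\Lambda)\cdots\mu_{d-1}(\Lambda)\mu_{d+1}(\Lambda)\gg e^{2K}R_0^{-2}\covol(\Lambda_d).
\end{equation*}
The map $g$ distorts covolumes by at most $R_0^{O(1)}$. For large $K$ it follows that $g\Lambda_d$ realizes $h_d(g\Lambda)$.

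Consequently $P_{g\Lambda}=P_{g\mathcal{F}}$ for a subchain $\mathcal{F}$ of $(\Lambda_d)_d$. Summing \eqref{eq:chain} over all subchains we find that, for every $\Lambda$ of covolume one,
\begin{equation*}
	\int_{\B}f(g_{R_0,A}\Lambda)dA\leq C_1f(\Lambda),\qquad C_1=4^nC_0.
\end{equation*}
We iterate this $l$ times. By \eqref{eq:compose} the resulting maps are $g_{R_0^l,A}$ with $A=A_1+R_0^{-2}A_2+\dots+R_0^{2-2l}A_l$. Since $\Vert A-A_1\Vert\leq\frac13$, the matrix $A$ covers $\frac12\B$ as $A_1$ runs over $\B$. Hence
\begin{equation*}
	\int_{\frac12\B}f(g_{R_0^l,A}\Lambda)dA\leq C_1^lf(\Lambda).
\end{equation*}
The constant $C_1$ does not depend on $R_0$, so we may choose $R_0$ with $C_1\leq R_0^\epsilon$. Passing from $R$ to the nearest power of $R_0$ changes the minima by bounded factors. Finally, $\B$ is covered by finitely many translates $A_0+\frac12\B$, and the lattices $g_{1,A_0}\Lambda$ stay in a compact set.
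\end{proof}

\section{Counting almost isometric sublattices}

Let $\mathcal{N}_k(\Lambda,V)$ be the number of sublattices of $\Lambda$ of rank $k$ and covolume at most $V$. We show that this number is controlled by the monomials in Proposition~\ref{pr:moment}.

\begin{lemma}\label{lm:sublattices}
Let $\Lambda\subset\R^{2n}$ have covolume one and successive minima $\mu_j$, and let $V\geq1$. For $1\leq k\leq n-1$ we have
\begin{equation*}
	\mathcal{N}_k(\Lambda,V)\ll V^{O(1)}(1+\abs{\log\mu_1})^k\max_c\prod_{j=1}^{2n}\mu_j^{-c_j},
\end{equation*}
where $c$ runs over the finitely many admissible vectors with integer entries. For $k=n$ the same bound holds with the additional factor $\prod_{\mu_j<1}\mu_j^{-1}$.
\end{lemma}

\begin{proof}
We sort the sublattices $W$ by powers of two $B_1\leq\dots\leq B_k$ such that the $i$-th minimum of $W$ lies in $(B_i/2,B_i]$. Then $B_i\geq\mu_i$ and $\prod_iB_i\ll V$. There are $\ll(1+\abs{\log\mu_1}+\log V)^k$ such tuples, so we may fix one.

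Each $W$ has a basis with $\abs{w_i}\ll B_i$. Adding to $w_j$ integer multiples $m_{ij}w_i$ with $i<j$ and $\abs{m_{ij}}\leq B_j/B_i$ produces at least $\prod_{i<j}B_j/B_i$ bases of this kind. The lattice $\Lambda$ has $\ll\prod_j\max(1,B/\mu_j)$ vectors of length $\ll B$. With $b_i=\log B_i$ and $\ell_j=\log\mu_j$, the number of $W$ is therefore $\ll e^{\Sigma}$, where
\begin{equation*}
	\Sigma=\sum_{i=1}^k\Big(\sum_{j=1}^{2n}(b_i-\ell_j)_+-(2i-k-1)b_i\Big).
\end{equation*}

Let $a$ be the number of negative $b_i$. For $s\geq0$ put
\begin{equation*}
	p(s)=\sharp\{j\colon-\ell_j>s\},\qquad q(s)=\sharp\{i\colon-b_i>s\}.
\end{equation*}
Both functions are non-increasing and right continuous, and $q\leq\min(a,p)$. All integrals below are over $s\geq0$, and $\lesssim$ denotes inequality up to an additive error $O(1+\log V)$. We have
\begin{equation}\label{eq:budget}
	\sum_{i>a}b_i\lesssim\int q\leq\int p=\sum_j(\ell_j)_++O(1).
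\end{equation}

The indices $i\leq a$ contribute exactly $\int\big(p(a-q)+q(q-k)\big)$ to $\Sigma$. For $i>a$ we have $0\leq b_i\lesssim\sum_j(\ell_j)_+$ by \eqref{eq:budget}, and so
\begin{equation*}
	\sum_j(b_i-\ell_j)_+=\int p+2nb_i-\sum_j\min((\ell_j)_+,b_i)\lesssim\int p+(2n-1)b_i.
\end{equation*}
The numbers $2n+k-2i$ with $a<i\leq k$ decrease and have mean $2n-1-a$, while the $b_i$ increase. By Chebyshev's sum inequality and \eqref{eq:budget}, the indices $i>a$ contribute
\begin{equation*}
	\lesssim(k-a)\int p+\sum_{i>a}(2n+k-2i)b_i\lesssim(k-a)\int p+(2n-1-a)\int q.
\end{equation*}
Adding the two parts and using $q\leq a$ we arrive at
\begin{equation*}
	\Sigma\lesssim\int\big(kp+q(p_0-p)\big),\qquad p_0=2n-1-k.
\end{equation*}

Let $s_0\geq0$ be minimal with $p(s_0)\leq p_0$, and put $a_0=q(s_0)\leq\min(k,p_0)$. For $s<s_0$ we have $p>p_0$ and $q\geq a_0$. For $s\geq s_0$ we have $p\leq p_0$ and $q\leq\min(a_0,p)$. In both cases the integrand is at most $\Psi_k(p)$, where
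\begin{equation*}
	\Psi_k(d)=kd+\min(a_0,d)(2n-1-k-d).
\end{equation*}

Suppose that $k\leq n-1$. Put $c_j=\Psi_k(j)-\Psi_k(j-1)$ for $j\leq p(0)$ and $c_j=0$ otherwise. Then $\int\Psi_k(p)=-\sum_jc_j\ell_j$. The differences of $\Psi_k$ are $2(n-j)$ for $j\leq a_0$ and $k-a_0$ for $j>a_0$, so they are non-negative and non-increasing. For $d\leq n\leq p_0$ we have $\Psi_k(d)\leq d(2n-1-d)$. Hence $c$ is admissible, as required.

If $k=n$, then $a_0\leq n-1$ and $\Psi_n(d)\leq d+\Psi_{n-1}(d)$. The extra term produces the factor $\exp\int p=\prod_{\mu_j<1}\mu_j^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:count}]
Let $G=Q^{1/2}$ and $R=H^{1/k}$. Fix a finite $\frac1{10}$-net in $O(n)$. To each $O_0$ in the net we attach the lattice
\begin{equation*}
	\Lambda_{O_0}=\Big\{\tfrac{1}{\sqrt2}\big(Gv-O_0Gv',\,Gv+O_0Gv'\big)\colon v,v'\in\Z^n\Big\}.
\end{equation*}
These lattices have covolume one and lie in a compact set depending only on $\Omega$.

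Let $(X,X')$ be counted by $N_k(H,\delta)$. The map $GXv\mapsto GX'v$, for $v\in\R^k$, has singular values in $[e^{-\delta/2},e^{\delta/2}]$. By the polar decomposition it is within $O(\delta)$ of the restriction of some $O\in O(n)$. Choose $O_0$ in the net such that $O_1=O_0O$ satisfies $\Vert O_1-1\Vert\leq\frac1{10}$. The columns of $X$ and $X'$, taken in pairs, span a sublattice $W\subset\Lambda_{O_0}$ of rank $k$ and covolume $\ll H$. The pair $(O_0,W)$ determines $(X,X')$ modulo $\Gamma_k$.

Every $w=(x,y)$ in the real span of $W$ has the form $((1-O_1)z,(1+O_1)z)+O(\delta\abs{w})$ with $z\in\R^n$. Thus $\abs{x+A_0y}\ll\delta\abs{w}$, where
\begin{equation*}
	A_0=-(1-O_1)(1+O_1)^{-1}
\end{equation*}
is antisymmetric and has norm at most $\frac1{10}$. The components $y$ lie in a subspace of $\R^n$ of dimension $k$. Consider those $A\in\B$ for which $A-A_0$ has norm at most $R^{-2}$ on this subspace. The condition restricts $k(2n-1-k)/2$ coordinates, so these $A$ have measure $\gg R^{-k(2n-1-k)}=H^{-(2n-1-k)}$. For each of them $\abs{g_{R,A}w}\ll R^{-1}(1+\delta R^2)\abs{w}$, and hence
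\begin{equation*}
	\covol(g_{R,A}W)\leq V,\qquad\text{for some fixed } V\geq 1 \text{ with } V\asymp(1+\delta R^2)^k.
\end{equation*}
Summing over the pairs gives
\begin{equation*}
	N_k(H,\delta)\ll H^{2n-1-k}\sum_{O_0}\int_{\B}\mathcal{N}_k(g_{R,A}\Lambda_{O_0},V)dA.
\end{equation*}

We have $R^{-1}\ll\mu_1(g_{R,A}\Lambda_{O_0})\ll1$. For $k\leq n-1$ the integral is $\ll V^{O(1)}R^\epsilon$ by Lemma~\ref{lm:sublattices} and Proposition~\ref{pr:moment}. For $k=n$ we note that every sublattice of $g_{R,A}\Lambda_{O_0}$ has covolume $\gg R^{-n}$. The additional factor in Lemma~\ref{lm:sublattices} is therefore $\ll R^n=H$.
\end{proof}

\section{Bounds via amplification}

In this section and the next, $\tau$ and $T$ are as in Theorem~\ref{th:sup}, and $T$ is large. Implied constants may depend on $\eta$. We put $N=n(n-1)/2$. We use the amplification method of Iwaniec and Sarnak \cite{IS95}. The lower bound for the amplifier comes from a zero-free region, as it does for $GL_2$ in \cite{Yo18}, \cite{HX17} and \cite{As19}.

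We need the following bound of Marshall \cite[Theorem~1.3]{Ma16} for the spherical functions $\varphi_t$ of $SL_n(\R)$. If $h$ lies in a fixed compact subset of $\mathfrak{a}$, and $t/T$ lies in a fixed compact set of regular elements, then
\begin{equation}\label{eq:marshall}
	\varphi_t(\exp h)\ll\prod_{i<j}(1+T\abs{h_i-h_j})^{-\frac12}.
\end{equation}

\begin{prop}\label{pr:amp}
There is $c=c(n)>0$ such that, for $Q\in\Omega$,
\begin{equation*}
	\int_{\substack{t\in\mathfrak{a}\\ \abs{t-\tau}\leq c/\log T}}\abs{E_n(Q,it)}^2dt\ll T^{N-\frac{n(n-2)}{4(n+2)}+\epsilon}.
\end{equation*}
\end{prop}

\begin{proof}
Put
\begin{equation*}
	\delta=T^{-\frac{n}{2(n+2)}}\quad\text{and}\quad L=\delta^{-\frac n2},\qquad\text{so that}\quad T^{-\frac12}=\delta^{1+\frac2n}.
\end{equation*}

As in \cite[Section~2.2]{Ma16}, we translate a fixed non-negative Paley--Wiener function to $\tau$, symmetrize it, and take the inverse spherical transform. We multiply the result by a fixed bump function of $\log\det(S^{-1}Y)$. This gives a point-pair invariant $\Phi_0$ on $\Pc_n$, supported on $d(S,Y)\ll1$, with $\vert\hat\Phi_0(it)\vert\geq1$ for $t\in\R^n$ and $\abs{t-\tau}\leq1$. Let $\Phi(S,S')=\int\Phi_0(S,Y)\overline{\Phi_0(S',Y)}dY$. The Plancherel density near $\tau$ is $\ll T^N$, so spherical inversion and \eqref{eq:marshall} give
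\begin{equation}\label{eq:kernel}
	\Phi(S,S')\ll T^N\prod_{i<j}(1+T\abs{h_i-h_j})^{-\frac12},
\end{equation}
where the $e^{h_i}$ are the eigenvalues of $S^{-1}S'$.

Let $\mathcal{X}$ be the set of $X\in\mathcal{M}_n$ for which $p=\abs{\det X}$ is a prime in $(L,2L]$. Define
\begin{equation*}
	F(Y)=\sum_{X\in\mathcal{X}}p^{i\tau_1-\frac{n-1}{2}}\log(p)\,\Phi_0(Q[X],Y).
\end{equation*}
By \eqref{eq:selberg} and \eqref{eq:hecke},
\begin{equation*}
	\int_{\Pc_n/\Gamma_n}F(Y)E_n(Y,it)dY=2\hat\Phi_0(it)E_n(Q,it)\sum_{j=1}^n\sum_{L<p\leq2L}p^{i(\tau_1-t_j)}\log p.
\end{equation*}
Let $t\in\R^n$ with $\abs{t-\tau}\leq2c/\log T$. For small $c$ the sum with $j=1$ has real part $\gg L$. For $j>1$ we have $\abs{\tau_1-t_j}\asymp T$, which is a fixed power of $L$. These sums are $o(L)$ by the Vinogradov--Korobov zero-free region \cite[Chapter~8]{IK04}. Note also that $E_n(Q,it)$ depends only on the projection of $t$ to $\mathfrak{a}$. Thus \eqref{eq:bessel} bounds the integral in the statement by
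\begin{equation}\label{eq:pretrace}
	\ll L^{-2}\Vert F\Vert_2^2\log T\ll L^{-n-1}T^\epsilon\mathcal{S},\qquad\mathcal{S}=\sum_{(X,X')\in\mathcal{X}^2/\Gamma_n}\abs{\Phi(Q[X],Q[X'])}.
\end{equation}

To estimate $\mathcal{S}$ we smooth at scale $\delta$. Let $\Phi^\sharp(Y,Y')$ be the supremum of $\abs{\Phi(S,S')}$ over $d(S,Y)\leq\delta$ and $d(S',Y')\leq\delta$. Put $G(Y)=\delta^{-N-n}\sharp\{X\in\mathcal{X}\colon d(Q[X],Y)\leq\delta\}$. Schur's test, \eqref{eq:L2} and Proposition~\ref{pr:count} give
\begin{equation}\label{eq:schur}
	\mathcal{S}\ll\int_{\Pc_n/\Gamma_n}\int_{\Pc_n}G(Y)\Phi^\sharp(Y,Y')G(Y')dY'dY\ll\delta^{-N-n}L^{n+\epsilon}\int_{\Pc_n}\Phi^\sharp(1,Y)dY.
\end{equation}

We compute the last integral in polar coordinates $h_1\leq\dots\leq h_n$. The $h_i$ are bounded and the density is $\ll\prod_{i<j}\abs{h_i-h_j}$. By the min-max principle, moving both arguments by $\delta$ changes each $h_i$ by at most $2\delta$. In view of \eqref{eq:kernel}, the integrand is at most $T^N$ times a product over the pairs $i<j$. Each factor is $\ll\delta$, and it is $\ll T^{-1/2}=\delta^{1+2/n}$ if $\abs{h_i-h_j}>8\delta$.

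Consider the region where exactly $r$ of the gaps $h_{i+1}-h_i$ exceed $8\delta$. It has measure $\ll\delta^{n-1-r}$, and on it at least $N-\binom{n-r}{2}\geq rn/2$ pairs satisfy $\abs{h_i-h_j}>8\delta$. Its contribution is thus
\begin{equation*}
	\ll T^N\delta^{N+r}\delta^{n-1-r}=T^N\delta^{N+n-1}.
\end{equation*}
By \eqref{eq:schur} we get $\mathcal{S}\ll T^N\delta^{-1}L^{n+\epsilon}$. Hence \eqref{eq:pretrace} is $\ll T^{N+\epsilon}(\delta L)^{-1}$, which is the stated bound.
\end{proof}

\section{From short averages to individual values}

For $GL_2$ this step is due to Young \cite{Yo18}, who adapted an argument of Heath-Brown. In several variables it is convenient to use the Fourier transform.

\begin{lemma}\label{lm:point}
For $Q\in\Omega$ we have
\begin{equation*}
	\abs{E_n(Q,i\tau)}^2\ll1+T^\epsilon\int_{\substack{t\in\mathfrak{a}\\ \abs{t-\tau}\leq\log T}}\abs{E_n(Q,it)}^2dt.
\end{equation*}
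\end{lemma}

\begin{proof}
Write $\lambda_{ij}=\lambda_i-\lambda_j$ and
\begin{equation*}
	\mathcal{E}_n(Y,\lambda)=\Xi_n(\lambda)E_n(Y,\lambda),\qquad\Xi_n(\lambda)=\prod_{i<j}(1-\lambda_{ij}^2)\Gamma_{\R}(1+\lambda_{ij})\zeta(1+\lambda_{ij}).
\end{equation*}
The functional equations \cite{La76} say that $\mathcal{E}_n$ is symmetric in $\lambda$. By \eqref{eq:stages} and Lemma~\ref{lm:theta} with $k=n-1$,
\begin{equation*}
	\mathcal{E}_n(Q,\lambda)=\int_{\Pc_{n-1}/\Gamma_{n-1}}\vartheta_Q^*(Y)\,\mathcal{E}_{n-1}\big(Y,(\lambda_{jn})_{j<n}\big)dY.
\end{equation*}
Induction on $n$, using \eqref{eq:theta_decay} and homogeneity in $Y$, shows that $\mathcal{E}_n(Y,\lambda)$ is entire in $\lambda$, and that it is $\ll\Vert Y\Vert^{O(1)}$ uniformly for bounded $\Re(\lambda)$.

For $z\in\mathfrak{a}\otimes\C$ put $z^2=\sum_jz_j^2$ and
\begin{equation*}
	f(z)=e^{z^2}\,\mathcal{E}_n(Q,i\tau+z)/\Xi_n(i\tau).
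\end{equation*}
This function is bounded on every tube with bounded base. Suppose that $\Re(z)$ is a permutation of $2\rho$. Then symmetry, absolute convergence, Stirling's formula and the bounds $\abs{\zeta(1+iv)}^{\pm1}\ll\log\abs{v}$ for $\abs{v}\geq2$ give $f(z)\ll T^{O(1)}$. By the three lines theorem the same bound holds whenever $\Re(z)$ lies in the convex hull of these points, which is a neighbourhood of $0$ in $\mathfrak{a}$.

Let $f_1(y)=e^{-\abs{y}^2}f(iy)$ for $y\in\mathfrak{a}$. Shifting contours shows that its Fourier transform satisfies $\hat f_1(x)\ll T^{O(1)}e^{-c\abs{x}}$ for some $c>0$. We truncate the inversion formula at a large multiple of $\log T$. The Cauchy--Schwarz inequality and Plancherel's theorem then give
\begin{equation*}
	\abs{E_n(Q,i\tau)}^2=\abs{f_1(0)}^2\ll1+(\log T)^{n-1}\int_{\mathfrak{a}}\abs{f_1(y)}^2dy.
\end{equation*}
The range $\abs{y}>\log T$ is negligible. In the remaining range we have $\Xi_n(i\tau+iy)/\Xi_n(i\tau)\ll T^\epsilon e^{O(\abs{y})}$, so that $f_1(y)\ll T^\epsilon\abs{E_n(Q,i\tau+iy)}$.
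\end{proof}

\section{The proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{th:mean}]
Let $u\in\mathfrak{F}$ have type $\nu$ with $\abs{\nu}\leq T$. Since $\kappa\geq1$ and $\abs{\Re(\nu_j)}\leq\frac12$, we have $\gamma_\nu(0)\neq0$. Since $-\nu$ is a permutation of $\overline\nu$, we have $\abs{\gamma_{-\nu}(0)}=\abs{\gamma_\nu(0)}$. For large $\sigma$, Lemma~\ref{lm:theta} and the residue theorem give
\begin{equation}\label{eq:afe}
	Z(u,0;Q)=\frac{1}{2\pi i}\int_{(\sigma)}\frac{\gamma_\nu(w)Z(u,w;Q)+\gamma_{-\nu}(w)Z(u^\vee,w;Q^{-1})}{\gamma_\nu(0)}e^{w^2}\frac{dw}{w}.
\end{equation}
The functions $u^\vee$ also form a spectral family, so it suffices to treat the first term.

We split $Z(u,w;Q)$ into the finite sums $Z_H(u,w)$ over $H/2<\det(Q[X])^{1/2}\leq H$, where $H\gg1$ runs over powers of two. Let $I_H(u)$ be the contribution of $Z_H$ to \eqref{eq:afe}. In $I_H(u)$ we may move the contour to any line $\Re(w)=\sigma>0$. There Stirling's formula gives
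\begin{equation*}
	\gamma_\nu(w)/\gamma_\nu(0)\ll_\sigma T^{\frac{k\sigma}{2}}e^{O(\abs{w})}.
\end{equation*}
Write $\Vert\cdot\Vert$ for the $L^2$-norm over $\{u\in\mathfrak{F}\colon\abs{\nu(u)}\leq T\}$ and put $H_0=T^{k/2}$. Lemma~\ref{lm:sieve} and Proposition~\ref{pr:count} yield
\begin{equation*}
	\Vert Z_H(\cdot,w)\Vert^2\ll_\sigma T^{\frac{k(k+1)}{2}}H^{n-k-1-2\sigma+\epsilon}\big(1+H^{2/k}/T\big)^C.
\end{equation*}
Note that $T^{k(k+1)/2}H_0^{n-k-1}=T^{nk/2}$. By Minkowski's integral inequality we get
\begin{equation*}
	\Vert I_H\Vert\ll_\sigma T^{\frac{nk}{4}}H^\epsilon\Big(\frac{H}{H_0}\Big)^{\frac{n-k-1}{2}-\sigma}\Big(1+\frac{H}{H_0}\Big)^{\frac Ck}.
\end{equation*}
We take $\sigma=\epsilon$ if $H\leq H_0$, and $\sigma=n+C$ otherwise. The sum over $H$ is then $\ll T^{nk/4+O(\epsilon)}$, which proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take $k=n-1$. For \eqref{eq:cusp} we use the family $\phi\det^{-it/2}$. For \eqref{eq:borel} we use the family $E_{n-1}(\cdot,it)$, together with \eqref{eq:stages} and the bound $\zeta(1+iv)^{-1}\ll\log(2+\abs{v})$.
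\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sup}]
By continuity we may assume that $T$ is large. We cover the range of integration in Lemma~\ref{lm:point} by $(\log T)^{O(1)}$ balls of radius $c/(2\log T)$. Their centres satisfy the regularity condition with $\eta/2$ in place of $\eta$. Applying Proposition~\ref{pr:amp} to each ball gives the result.
\end{proof}

\appendix

\section{Averaging over antisymmetric matrices}\label{app}

Here we prove Lemma~\ref{lm:flag}. We use the following standard identity. If $g$ is an isomorphism between Euclidean spaces of dimension $l$, then
\begin{equation}\label{eq:harmonic}
	\int\prod_{j=1}^lr_j(g)^{-(l+1-2j)}=1,
\end{equation}
where the integral is over all complete flags with the rotation invariant probability measure. Indeed, the integrand is the Jacobian of $g$ on the flag manifold.

\begin{lemma}\label{lm:columns}
Let $1\leq a\leq l-1$, let $A$ be a variable antisymmetric $l\times l$ matrix, and let $L$ be any real $l\times l$ matrix. Let $X_d$ consist of the first $d$ columns of $A+L$, and put $D_d=\det(1+X_d^tX_d)$. Then
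\begin{equation*}
	\int D_1^{-1}\cdots D_{a-1}^{-1}D_a^{-\frac{l-a+1}{2}}\ll_l1\qquad\text{and}\qquad\int D_a^{-\frac l2}\ll_l1.
\end{equation*}
Both integrals are over all real values of the $a(2l-1-a)/2$ entries $A_{ij}$ with $j\leq a$ and $i>j$.
\end{lemma}

\begin{proof}
Let $x$ be the last column of $X_a$ and put $G=(1+X_{a-1}X_{a-1}^t)^{-1}$. Then $D_a=D_{a-1}(1+x^tGx)$, with $D_0=1$. The last $l-a$ entries of $x$ are free variables which do not occur in $X_{a-1}$. Let $G_0$ be the corresponding principal block of $G$. Since $0<G\leq1$, Fischer's inequality gives $\det G_0\geq\det G=D_{a-1}^{-1}$. After completing the square we obtain
\begin{equation*}
	\int_{\R^{l-a}}(1+x^tGx)^{-\frac{l-a+1}{2}}\ll(\det G_0)^{-\frac12}\leq D_{a-1}^{\frac12}.
\end{equation*}
For $a>1$ the exponent of $D_{a-1}$ is now $-(l-a+2)/2$, and the first bound follows by induction on $a$.

Conjugation by $O(a)\subset O(l)$ preserves the measure, so the first bound holds for every orthonormal basis of $\R^a$. The quantity $D_a$ does not depend on this basis. By \eqref{eq:harmonic}, applied to $v\mapsto(X_av,v)$, the average of $D_1^{-1}\cdots D_{a-1}^{-1}$ over all bases is $D_a^{-(a-1)/2}$. This gives the second bound.
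\end{proof}

\begin{lemma}\label{lm:special}
Let $0\leq a\leq n-1$ and $m=n-1-a$. Let $V_1\subset\dots\subset V_a$ be the beginning of a complete flag in $\R^{2n}$, and let $U$ be any subspace of dimension at most $n-1$. With $g=g_{R,A}$ we have
\begin{equation*}
	\int_{\B}\prod_{j\leq a}r_j(g)^{-2(n-j)}dA\ll_n1\quad\text{and}\quad\int_{\B}\prod_{j\leq a}r_j(g)^{-2(n-j)}\Big(\frac{J(g,V_a)}{J(g,U)}\Big)^mdA\ll_n1.
\end{equation*}
\end{lemma}

\begin{proof}
We first arrange that $V_a$ and $U$ are graphs over subspaces of the $y$-space. For $(x,y)\neq0$, the set of antisymmetric $P$ with $y+Px=0$ is empty or has codimension $n-1$. The projective spaces of $V_a$ and $U$ have dimension at most $n-2$. Thus $(x,y)\mapsto y+Px$ is injective on both subspaces for almost all $P$. By compactness of the Grassmannians we can choose $P\in\frac12\B$ with $\abs{y+Px}\gg_n\abs{(x,y)}$ on $V_a\cup U$.

Put $y'=y+Px$ and $A'=(1-AP)^{-1}A$. Then $A'$ is antisymmetric and
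\begin{equation*}
	x+Ay=(1-AP)(x+A'y').
\end{equation*}
For bounded $A$ we have $\abs{g_{R,A}(x,y)}\asymp R\abs{x+Ay}+R^{-1}\abs{(x,y)}$. It follows that $\abs{g_{R,A}(x,y)}\asymp\abs{g_{R,A'}(x,y')}$. The map $A\mapsto A'$ embeds $\B$ into $2\B$ with Jacobian $\asymp1$. At the cost of integrating over $2\B$, we may therefore assume that $V_a$ and $U$ both have the form $\{(Ly,y)\}$, where $y$ runs over a subspace of $\R^n$ and $L$ is bounded. The maps $L$ for $V_a$ and $U$ need not agree.

For such a graph $V$ of dimension $d$ we have
\begin{equation*}
	J(g,V)\asymp R^{-d}D(V)^{\frac12},\qquad D(V)=\det(1+X^tX)\geq1,
\end{equation*}
where $X$ is the restriction of $R^2(A+L)$ to the projection of $V$. Choose an orthonormal basis of $\R^n$ whose first $d$ vectors span the projection of $V_d$ for each $d\leq a$, and put $D_d=D(V_d)$. Then
\begin{equation*}
	\prod_{j\leq a}r_j(g)^{-2(n-j)}\asymp R^{a(2n-1-a)}D_1^{-1}\cdots D_{a-1}^{-1}D_a^{-(n-a)}.
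\end{equation*}
The power of $R$ cancels when we rescale the variables in the first $a$ columns of $A$ by $R^2$. Since $n-a\geq(n-a+1)/2$, the first bound follows from Lemma~\ref{lm:columns}.

The second integrand has the additional factor $\asymp R^{em}D_a^{m/2}D(U)^{-m/2}$, where $e=\dim U-a\leq m$. The exponent of $D_a$ becomes $-(n-a+1)/2$, which Lemma~\ref{lm:columns} still allows. If $e\leq0$, we are done because $D(U)\geq1$.

If $e\geq1$, we can choose the next $e$ basis vectors inside the projection of $U$. Let $A''$ be the lower right block of $A$, of size $l=n-a=m+1$. Deleting rows or columns of $X$ does not increase $\det(1+X^tX)$. Hence $D(U)\geq D''$, where $D''$ is formed from the first $e$ columns of $R^2A''$ plus a constant matrix. The second bound of Lemma~\ref{lm:columns} gives
\begin{equation*}
	\int_{\Vert A''\Vert\leq2}(D'')^{-\frac l2}dA''\ll R^{-e(2l-1-e)}\leq R^{-el}.
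\end{equation*}
By H\"older's inequality the integral of $(D'')^{-m/2}$ is $\ll R^{-em}$. The $D_d$ do not involve $A''$, so this cancels the factor $R^{em}$, and we conclude as before.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:flag}]
By H\"older's inequality it suffices to treat a finite set of vectors whose convex hull contains all admissible vectors. Every admissible $c$ is a convex combination of vectors with the same entries $c_1,\dots,c_n$, with $c_j=c_n$ for $n\leq j\leq b$, and with $c_j=0$ for $j>b$. Here $n\leq b\leq2n$. For fixed $b$ these vectors depend linearly on $(c_1,\dots,c_n)$. We may therefore assume that $(c_1,\dots,c_n)$ is a vertex of the polytope
\begin{equation*}
	c_1\geq\dots\geq c_n\geq0,\qquad\psi(d):=c_1+\dots+c_d\leq\psi^*(d):=d(2n-1-d)\ \text{ for }d\leq n.
\end{equation*}

Call $d<n$ a break if $c_d>c_{d+1}$, and call $n$ a break if $c_n>0$. Let $d_1<\dots<d_r$ be the breaks and put $d_0=0$. The function $\psi$ is linear between consecutive breaks and constant after $d_r$, while $\psi^*$ is strictly concave and non-decreasing on $\{0,\dots,n\}$. If $\psi(d_i)<\psi^*(d_i)$ for some $i\geq 1$, we could move $\psi(d_i)$ slightly in either direction, keeping this shape, without leaving the polytope. At a vertex we thus have $\psi(d_i)=\psi^*(d_i)$ for all $i$. In other words, on each block $(d_{i-1},d_i]$ the entries of $c$ equal the mean of $2(n-j)$ over that block.

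Apply \eqref{eq:harmonic} to the map induced by $g$ on $V_{d_i}/V_{d_{i-1}}$. It shows that the product of $r_j(g)^{-c_j}$ over the block is the average of the product of $r_j(g)^{-2(n-j)}$ over all flags between $V_{d_{i-1}}$ and $V_{d_i}$.

If $d_r<n$ or $b=n$, then $c_j=0$ for $j>d_r$. We average in every block and use the first bound of Lemma~\ref{lm:special} with $a=\min(d_r,n-1)$.

If $d_r=n$ and $b>n$, put $a=d_{r-1}$. Then $c_j=n-1-a=m$ for $a<j\leq b$, and these indices contribute $(J(g,V_a)/J(g,V_b))^m$. Let $U$ be the orthogonal complement of $V_b$ with respect to the form $x\cdot y$, so that $\dim U\leq n-1$. Since $g$ preserves this form and has determinant one, we have $J(g,V_b)=J(g,U)$. We average in the blocks up to $a$ and use the second bound of Lemma~\ref{lm:special}.
\end{proof}

\end{document}
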